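# Kubo's Formula for the Hall Conductance is Exact in a Mobility Gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work justifies linear response theory for disordered quantum Hall systems with the limits taken in the physical order. A voltage $\beta$ is switched on at rate $\varepsilon$ in a two-dimensional lattice system whose Fermi energy lies in a mobility gap. We prove that for every sufficiently small *fixed* $\beta$ the time-averaged current converges to $\beta\,\sigma_{\mathrm H}$ as $\varepsilon\to0$, where $\sigma_{\mathrm H}$ is the quantized Kubo conductance. There are no nonlinear corrections. The measured conductance converges uniformly in $\beta$, so the adiabatic limit and the weak-field limit commute. Convergence in a mobility gap with $\varepsilon\ll\beta$ was previously known when $\beta\to0$ with $\varepsilon=\exp(-\beta^{-p})$.

At fixed voltage the number of relevant level crossings diverges as $\varepsilon\to0$, so we do not follow eigenfunctions through the driving. Using functions of the Liouville super operator, we show that energy moves at finite speed in slow time. It follows that states in the mobility gap spread more slowly than any power of $1/\varepsilon$.

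## 1 Introduction

Kubo's formula [Kub57] has been the standard way to compute conductivities since the 1950s, and its derivation has long been questioned [vK71]. To justify it in a quantum model is Problem 4B on Simon's list [Sim84].

### 1.1 The basic ideas of linear response theory

One prepares a system in equilibrium, switches on a perturbation of strength $\beta$ at rate $\varepsilon$, solves the Liouville equation and measures a current. Kubo's formula results from letting $\beta\to0$ first and $\varepsilon\to0$ afterwards. This computation has been made rigorous in great generality [BGKS05, DL17]. Lee and Lein motivate their calculus for super operators [LL22] by the wish to simplify its hypotheses.

Experiments take place in the opposite regime, $\varepsilon\ll\beta$. The perturbation then acts for so long that first-order perturbation theory does not describe the evolution. The basic question is whether the measured conductance is nevertheless given by Kubo's formula.

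The quantum Hall effect is the most precise test. Its plateaus occur when the Fermi energy lies in a *mobility* gap, that is, in spectrum made up of localized states [BES94, AG98]. Adiabatic theorems that rely on a spectral gap do not apply there.

### 1.2 Setting and main results

We write $|x|=\max\{|x_1|,|x_2|\}$, $\langle x\rangle=1+|x|$ and $A(x,y)=\langle\delta_x,A\delta_y\rangle$.

**Assumption 1.1 (Disordered lattice hamiltonian).** *Let $H=T+V$ on $\ell^2(\mathbb Z^2)$. The operator $T$ is deterministic, bounded and selfadjoint, and $T(x,y)=0$ for $|x-y|>r$. The values $V(x)$ of the potential are independent and identically distributed with a bounded, compactly supported density.*

Arbitrary magnetic fields can be included in $T$. We normalize the Fermi energy to $0$.

**Assumption 1.2 (Mobility gap).** *There are $a\in(0,1]$, $\alpha_0\in(0,1)$ and $C,c>0$ such that*
$$\mathbb E\,\bigl|(H-z)^{-1}(x,y)\bigr|^{\alpha_0}\le C\,\mathrm e^{-c|x-y|}$$
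*whenever $\operatorname{Re}z\in\Delta:=(-5a,5a)$ and $\operatorname{Im}z\neq0$.*

This is the usual fractional moment condition [AG98]. It concerns only the unperturbed operator on the whole plane.

Let $P=1_{(-\infty,0]}(H)$, and let $\Lambda_k$ be the indicator function of $\{x_k\ge0\}$. Kubo's formula for the Hall conductance reads
$$\sigma_{\mathrm H}:=-\mathrm i\operatorname{Tr}\Bigl(P\bigl[[P,\Lambda_1],[P,\Lambda_2]\bigr]\Bigr).$$
Almost surely $2\pi\sigma_{\mathrm H}$ is an integer [ASS94, BES94, AG98, EGS05].

We use the driving protocol of De Roeck, Elgart and Fraas [DEF24]. Fix $g\in C^\infty(\mathbb R,[0,1])$ with $g=0$ on $(-\infty,-1]$ and $g=1$ on $[0,\infty)$, and set
$$H_b:=H+b\Lambda_2,\qquad H(s):=H_{\beta g(s)}.$$
In slow time $s=\varepsilon t$ the propagator and the state are defined by
$$\mathrm i\varepsilon\,\partial_sU(s,s')=H(s)\,U(s,s'),\qquad U(s',s')=1,\qquad \varrho(s):=U(s,-1)\,P\,U(s,-1)^*.$$
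The excess current through the line $x_1=0$ and the measured conductance are
$$j(s):=\operatorname{Tr}\bigl(\mathrm i[H,\Lambda_1]\,(\varrho(s)-P)\bigr),\qquad \sigma(\beta,\varepsilon):=\frac1\beta\int_0^1\mathrm ds\,j(s).$$
The trace exists by Lemma 2.4.

**Theorem 1.3 (Exactness of Kubo's formula).** *Suppose Assumptions 1.1 and 1.2 are satisfied. There is $\beta_0>0$ such that the following holds for all $\kappa>0$, $0<|\beta|\le\beta_0$ and $\varepsilon\in(0,1]$, with constants independent of $\beta$ and $\varepsilon$:*

1. *The measured conductance satisfies*
$$\mathbb E\,\bigl|\sigma(\beta,\varepsilon)-\sigma_{\mathrm H}\bigr|\le C_\kappa\,\frac{\varepsilon^{1-\kappa}}{|\beta|}.$$
*In particular, $\sigma(\beta,\varepsilon)\to\sigma_{\mathrm H}$ in $L^1(\mathbb P)$ as $\varepsilon\to0$ at fixed voltage.*
2. *For every $s\in[0,1]$ the instantaneous current satisfies*
$$\mathbb E\,\bigl|\beta^{-1}j(s)-\sigma_{\mathrm H}\bigr|\le C_\kappa\,\varepsilon^{-\kappa}\bigl(|\beta|+\varepsilon^{1/6}\bigr)^{1/2}.$$
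3. *Uniformly in the voltage, $\mathbb E\,|\sigma(\beta,\varepsilon)-\sigma_{\mathrm H}|\le C\,\varepsilon^{1/13}$. Hence the limits $\beta\to0$ and $\varepsilon\to0$ can be taken in either order or jointly.*

The main dynamical ingredient is the following.

**Theorem 1.4 (Localization under arbitrarily slow driving).** *Under the same assumptions, for all $\kappa>0$, $n\in\mathbb N$, $|\beta|\le\beta_0$, $\varepsilon\in(0,1]$ and $s\in[-1,1]$,*
$$\mathbb E\,\bigl|\bigl\langle\delta_x,\,U(s,-1)\,1_{[-2a,2a]}(H)\,\delta_y\bigr\rangle\bigr|\le C_{\kappa,n}\,\varepsilon^{-\kappa}\,\langle x-y\rangle^{-n}.$$

### 1.3 The state-of-the-art

In the presence of a spectral gap, Kubo's formula has been justified for Landau-type hamiltonians [ES04] and for interacting systems [BDF18, Teu20]. The absence of power-law corrections is also known in gapped settings [KS90, BDFL21, MM22].

The closest earlier result for a mobility gap is [DEF24]. There, $\mathbb E|\sigma(\beta,\varepsilon)-\sigma_{\mathrm H}|\to0$ is proved as $\beta\to0$ with $\varepsilon=\exp(-\beta^{-p})$ for some $p>0$. That proof follows local spectral patches through the whole driving. The patches have to grow as $\varepsilon$ decreases while their gaps stay larger than $\beta$, which ties the two parameters together. We are not aware of an earlier result on the adiabatic limit at fixed voltage, or on exact linearity, in a mobility gap.

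From [DEF24] we take the idea of confining a state by regions that are locally gapped. The difference is that our regions are chosen anew for each narrow energy window and each short interval of slow time.

Section 4 combines the filters of quasi-adiabatic continuation [HW05] with a superadiabatic iteration in the tradition of [JP93, Nen93]. Its conclusion is an analog of finite propagation speed for microhyperbolic systems [Ivr98]. The trace identity in Section 6.1 is a form of Thouless's pump formula [Tho83], and we handle switch functions as in [ASS94, EGS05].

### 1.4 Future developments

We treat independent electrons on a lattice and a bounded potential drop. Magnetic operators on the continuum would require unbounded versions of the super operators in Section 4, for which the calculus of [LL22] is a natural candidate. Uniform electric fields are not covered either, since they shift energies by more than the width of the mobility gap. The exponents in Theorem 1.3 (2) and (3) have not been optimized.

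### 1.5 Outline

Section 2 collects localization estimates and notation, and Section 3 explains the argument formally. Section 4 proves finite propagation speed in energy. Section 5 converts it into confinement in space and proves Theorem 1.4. The current is computed in Section 6. The stability of the mobility gap uses only standard techniques and is proved in Appendix A.

## 2 Localization in a mobility gap

Constants are deterministic. They do not depend on $\varepsilon$, $\beta$, times, energies or lattice sites. We write $A\approx B$ if $\|A-B\|=\mathcal O(\varepsilon^\infty)$, that is, $\|A-B\|\le C_n\varepsilon^n$ for all $n$.

### 2.1 Estimates on the Green function

Let $B_\ell(x)=\{y:|y-x|\le\ell\}$. For $B\subseteq\mathbb Z^2$ put $G_B=(1_BH_b1_B-z)^{-1}$, acting on $\ell^2(B)$.

We recall two standard consequences of Assumption 1.1, valid for any deterministic background [AM93, AW15]. If $\mathbb E_{x,y}$ averages only over $V(x)$ and $V(y)$, then
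$$\mathbb E_{x,y}|G_B(x,y)|^\alpha\le C_\alpha,\qquad 0<\alpha<1.\tag{2.1}$$
For intervals $I$, finite $B$ and real $z$, Wegner's estimate gives
$$\mathbb E\,\|1_I(H_b)\delta_x\|^2\le C|I|,\qquad \mathbb P\bigl(\|G_B\|>t\bigr)\le C|B|/t.\tag{2.2}$$
In particular, a given energy is almost surely not an eigenvalue.

**Lemma 2.1 (Stability of the mobility gap).** *There are $b_0\in(0,a]$ and $\alpha\in(0,1)$ such that the following holds uniformly for $|b|\le b_0$:*

1. *For $z\in\Delta$ and $u\in B=B_\ell(x)$ we have $\mathbb E|G_B(x,u)|^\alpha\le C\mathrm e^{-c|x-u|}$.*
2. *The spectrum of $H_b$ in $\Delta$ is almost surely pure point and simple. The normalized eigenfunctions satisfy*
$$\mathbb E\sum_{E\in\Delta}|\psi_E(x)|\,|\psi_E(y)|\le C\mathrm e^{-c|x-y|}.\tag{2.3}$$
3. *For $|E|\le2a$ the projections $P_b^E:=1_{(-\infty,E]}(H_b)$ satisfy*
$$\mathbb E|P_b^E(x,y)|\le C\mathrm e^{-c|x-y|},\qquad \mathbb E\bigl|\bigl(P_b^E-P_0^{E-b\Lambda_2(y)}\bigr)(x,y)\bigr|\le C\mathrm e^{-c|y_2|}.$$

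The proof is in Appendix A.

### 2.2 Algebras of local operators

**Definition 2.2.** *Consider random operators $A$ that depend on $\varepsilon$ and satisfy $\|A\|\le C$.*

1. *We write $A\in\mathcal A$ if $\mathbb E|A(x,y)|\le C_{\kappa,n}\,\varepsilon^{-\kappa}\langle x-y\rangle^{-n}$ for all $\kappa>0$ and $n$.*
2. *For $k=1,2$ we write $A\in\mathcal A_k$ if these bounds hold with an additional factor $\langle x_k\rangle^{-n}$.*
3. *We write $A\in\mathcal N$ if $\sup_{x,y}\mathbb E|A(x,y)|=\mathcal O(\varepsilon^\infty)$.*

Taking geometric means shows that decay in $x-y$ and decay in $x_k$ (or $y_k$) can be checked separately. It also shows that $\varepsilon^{-\kappa}$ may be replaced by one fixed power of $\varepsilon$, provided that power is independent of $n$.

**Lemma 2.3.**

1. *$\mathcal A$ is a $*$-algebra, $\mathcal A_1$ and $\mathcal A_2$ are $*$-ideals, and $[\Lambda_k,\mathcal A]\subseteq\mathcal A_k$. The class $\mathcal N$ is stable under adjoints and under multiplication by $\mathcal A$.*
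2. *Every $A\in\mathcal A_1\cap\mathcal A_2$ is almost surely trace class, and*
$$\mathbb E|\operatorname{Tr}A|\le C_\kappa\,\varepsilon^{-\kappa}\sup_x\mathbb E|A(x,x)|+\mathcal O(\varepsilon^\infty).$$
3. *$\operatorname{Tr}[A,B]=0$ if $A\in\mathcal A_1$ and $B\in\mathcal A_2$, or if $A\in\mathcal A$ and $B\in\mathcal A_1\cap\mathcal A_2$.*

**Proof.**

1. Since the entries are bounded,
$$\mathbb E|A(x,z)B(z,y)|\le C\,(\mathbb E|A(x,z)|)^{1/2}\,(\mathbb E|B(z,y)|)^{1/2}.$$
Sum over $z$ and use Peetre's inequality. For the commutator, note that $[\Lambda_k,A](x,y)\ne0$ forces $|x_k|\le|x-y|$.
2. The entries are almost surely summable. Split the trace at $|x|=\varepsilon^{-\kappa/2}$.
3. The double sum $\sum_{x,z}A(x,z)B(z,x)$ converges absolutely, almost surely. □

By Lemma 2.1, $\mathcal A$ contains $f(H_b)$ for every uniformly bounded, possibly random, function $f$ supported in $\Delta$. For $|E|\le2a$ it also contains $P_b^E$, and
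$$P_b^E=P_0^E\,(1-\Lambda_2)+P_0^{E-b}\,\Lambda_2\mod\mathcal A_2.\tag{2.4}$$

### 2.3 A priori bounds on the dynamics

**Lemma 2.4 (Light cone).** *Let $|\beta|\le1$ and $s,s'\in[-1,1]$. Then the following holds:*

1. $|U(s,s')(x,y)|\le C\mathrm e^{-\varepsilon|x-y|}$.
2. $\mathbb E|(\varrho(s)-P)(x,y)|\le C\varepsilon^{-C}\mathrm e^{-c\varepsilon(|x-y|+|x_2|)}$.
3. *The trace $j(s)$ exists almost surely, and $j(s)/\beta$ extends differentiably to $\beta=0$. Moreover, $\mathbb E|j(s)/\beta|+\mathbb E|\partial_\beta(j(s)/\beta)|\le C\varepsilon^{-C}$.*

**Proof.** Conjugation with the weight $\mathrm e^{\varepsilon|\cdot-y|}$ changes $H(s)$ by an operator of norm $\mathcal O(\varepsilon)$. Gronwall's lemma gives (1). Duhamel's formula gives the same bound for $\varepsilon\,\partial_\beta U$. Moreover,
$$\frac{\varrho(s)-P}\beta=-\frac{\mathrm i}\varepsilon\int_{-1}^s\mathrm ds'\,g(s')\,U(s,s')\,[\Lambda_2,P]\,U(s,s')^*,$$
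and $\mathbb E|[\Lambda_2,P](x,y)|\le C\mathrm e^{-c(|x-y|+|x_2|)}$. Thus this operator and its $\beta$-derivative both obey the bound in (2). Item (3) follows because $[H,\Lambda_1]$ has finite range and is supported in $|x_1|\le r$. □

In view of this lemma, we may assume from now on that $\varepsilon$ is small, depending on $\kappa$ and $n$.

## 3 Formal derivation of the Hall current

This section is motivation only. The state $\varrho=\varrho(s)$ is a projection that agrees with $P$ far from the potential step. Algebra alone then gives
$$j(s)=\beta\,\sigma_{\mathrm H}-\mathrm i\operatorname{Tr}\Bigl(\varrho\,\bigl[[\varrho,H_\beta],[\varrho,\Lambda_1]\bigr]\Bigr),\qquad s\in[0,1].$$
With a spectral gap, $[\varrho,H_\beta]$ would be negligible. In a mobility gap it need not be, because level crossings create superpositions of localized states.

The last term is the current carried by these states. If only the localized states within a distance $R$ of the step are disturbed, they can move a total charge of order $R$ across the line $x_1=0$. Over a time $1/\varepsilon$ this is a mean current of order $\varepsilon R$. So the task is to bound $R$.

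Let $\lambda$ be a very small power of $\varepsilon$. Energy changes at a speed of order $\|\partial_sH(s)\|$. A state whose energy is known to precision $\lambda$ therefore keeps this precision for a slow time $\lambda$. Regions that resonate with such a narrow window are rare, and the state cannot cross the nonresonant ones.

After each time step we decompose again into windows of width $\lambda$. Each decomposition spreads the state by a power of $1/\lambda$, and there are $\mathcal O(1/\lambda)$ steps. Hence $R\le\lambda^{-C}$.

Errors that leak into extended states may travel a distance $1/\varepsilon$. For this reason we control the energy to all orders in $\varepsilon$.

## 4 Rigorous construction of an adiabatic energy

This section is deterministic and uses no gap of any kind. Fix $\kappa\in(0,1/6]$ and put
$$\lambda:=\varepsilon^\kappa,\qquad\eta:=\lambda^2.$$
Note that $\varepsilon/\eta^2\le\varepsilon^{1/3}$ and $\varepsilon/\eta\le\lambda^4$.

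### 4.1 Two functions of the Liouville super operator

Choose a real Schwartz function $w$ with $\int w=1$ and compactly supported Fourier transform. For bounded selfadjoint $h$ define
$$\mathcal D_h(A):=\int_{\mathbb R}\mathrm dt\,w(t)\,\mathrm e^{\mathrm ith/\eta}A\,\mathrm e^{-\mathrm ith/\eta},\qquad
\mathcal I_h(A):=-\frac1\eta\int_{\mathbb R}\mathrm dt\,w(t)\int_0^t\mathrm du\,\mathrm e^{\mathrm iuh/\eta}A\,\mathrm e^{-\mathrm iuh/\eta}.$$
Both super operators preserve selfadjointness, and
$$A=\mathcal D_h(A)+\mathrm i\,[h,\mathcal I_h(A)].\tag{4.1}$$
The function $w$ is entire and decays rapidly on horizontal strips. Shifting the contour replaces $w(t)$ by $w(t+\mathrm iu)$ and yields
$$\bigl\|\mathrm e^{uh/\eta}\,\mathcal D_h(A)\,\mathrm e^{-uh/\eta}\bigr\|\le C_w\|A\|,\qquad u\in[-1,1].\tag{4.2}$$

### 4.2 The dressed hamiltonian

Let $\partial$ stand for the three derivations $\partial_s$, $\mathrm i[X_1,\cdot\,]$ and $\mathrm i[X_2,\cdot\,]$, where $X_1,X_2$ are the position operators. We use the norms
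$$|A|_m:=\sup_s\sum_{|\gamma|\le m}\eta^{|\gamma|}\,\|\partial^\gamma A(s)\|.$$
They satisfy $|AB|_m\le C_m|A|_m|B|_m$.

**Lemma 4.1.** *There is a smooth selfadjoint family $h(s)$ with the following properties:*

1. *$|h-H(\cdot)|_m\le C_m\,\varepsilon/\eta$ for all $m$, and $h(s)=H(s)$ for $s\notin(-1,0)$.*
2. $H(s)\approx h(s)+\varepsilon\,\mathcal I_{h(s)}(\partial_sh(s))$.
3. *For $\varphi\in C_{\mathrm c}^\infty(\mathbb R)$ and $E\in\mathbb R$, the operator $\varphi((h-E)/\lambda)$ is bounded in each norm $|\cdot|_m$, uniformly in $E$ and $\varepsilon$. In particular, its entries are bounded by $C_m\langle\eta(x-y)\rangle^{-m}$.*

**Proof.** Suppose $|\partial h|_m\le C_m$ for all $m$. Differentiating Duhamel's formula
$$\eta\,\partial\,\mathrm e^{\mathrm iuh/\eta}=\mathrm i\int_0^u\mathrm du'\,\mathrm e^{\mathrm iu'h/\eta}\,(\partial h)\,\mathrm e^{\mathrm i(u-u')h/\eta}$$
shows inductively that $|\mathrm e^{\mathrm iuh/\eta}|_m$ is bounded by a polynomial in $|u|$. For two such families, $|\mathrm e^{\mathrm iuh/\eta}-\mathrm e^{\mathrm iuh'/\eta}|_m$ is likewise bounded by a polynomial times $\eta^{-1}|h-h'|_m$. Consequently,
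$$|\mathcal I_h(\partial_sh)|_m\le C_m\eta^{-1},\qquad|\mathcal I_h(\partial_sh)-\mathcal I_{h'}(\partial_sh')|_m\le C_m\eta^{-2}|h-h'|_{m+1}.\tag{4.3}$$

Define
$$h_0:=H(\cdot),\qquad h_{n+1}:=H(\cdot)-\varepsilon\,\mathcal I_{h_n}(\partial_sh_n).$$
Since $\varepsilon\le\eta^2$, the first bound in (4.3) shows that each $h_n$ satisfies $|\partial h_n|_m\le C_{n,m}$. The second gives
$$|h_{n+1}-h_n|_m\le C_{n,m}\,(\varepsilon/\eta)\,\varepsilon^{n/3}.$$
By induction, $h_n(s)=H(s)$ for $s\notin(-1,0)$.

Choose $N=N(\varepsilon)\to\infty$ so slowly that $C_{n,m}\le\varepsilon^{-1/6}$ for $n,m\le N$, and set $h:=h_N$. Summing the differences proves (1). The error in (2) equals $h_{N+1}-h_N\approx0$. Item (3) follows from Fourier inversion and the bound on $|\mathrm e^{\mathrm iuh/\eta}|_m$, because $\lambda\ge\eta$. □

### 4.3 Finite speed of propagation in energy

By Lemma 4.1 (1),
$$v:=C_w\sup_s\|\partial_sh(s)\|\le C_w\|g'\|_\infty|\beta|+C\varepsilon^{1/3}.$$
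From now on $v$ denotes the deterministic right-hand side.

**Proposition 4.2.** *Let $I$ be an interval, possibly unbounded, and let $|s-s'|\le2$. Put $I^+:=\{E:\operatorname{dist}(E,I)\le v|s-s'|+\lambda\}$. Then*
$$1_{\mathbb R\setminus I^+}(h(s))\;U(s,s')\;1_I(h(s'))\approx0.$$

**Proof.** Let $\tilde U(s)$ be the propagator from $s'$ to $s$ for the hamiltonian $h+\varepsilon\,\mathcal I_h(\partial_sh)$. By Lemma 4.1 (2), $\tilde U(s)\approx U(s,s')$.

Put $k(s):=\tilde U(s)^*h(s)\tilde U(s)$. Equation (4.1) gives
$$\partial_sk=\tilde U^*\bigl(\partial_sh-\mathrm i[h,\mathcal I_h(\partial_sh)]\bigr)\tilde U=\tilde U^*\,\mathcal D_h(\partial_sh)\,\tilde U.$$
In the identity
$$\partial_s\mathrm e^{\pm k/\eta}=\Bigl(\pm\frac1\eta\int_0^1\mathrm du\,\mathrm e^{\pm uk/\eta}\,(\partial_sk)\,\mathrm e^{\mp uk/\eta}\Bigr)\,\mathrm e^{\pm k/\eta}$$
the bracket therefore has norm at most $v/\eta$, by (4.2). Gronwall's lemma yields
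$$\bigl\|\mathrm e^{\pm k(s)/\eta}\,\mathrm e^{\mp k(s')/\eta}\bigr\|\le\mathrm e^{v|s-s'|/\eta}.$$
With the upper sign we obtain, for every $E$,
$$\bigl\|1_{(E+v|s-s'|+\lambda,\infty)}(k(s))\;1_{(-\infty,E]}(k(s'))\bigr\|\le\mathrm e^{-\lambda/\eta}=\mathrm e^{-1/\lambda}.$$
The lower sign gives the same bound for decreasing energy. Conjugating back with $\tilde U(s)$ proves the claim. □

We now fix $\beta_0\le b_0$ with $4C_w\|g'\|_\infty\beta_0\le a$. This choice does not depend on $\kappa$. For $|\beta|\le\beta_0$ and small $\varepsilon$ it ensures
$$\theta:=2v+\lambda\le a\le1.\tag{4.4}$$

Apply the proposition to $I=(-\infty,0]$ and $I=(0,\infty)$. Since $h(-1)=H$ and $h(s)=H_\beta$ for $s\ge0$, we obtain:

**Corollary 4.3.** *For $s\in[0,1]$ we have $\varrho(s)\,1_{(\theta,\infty)}(H_\beta)\approx0$ and $(1-\varrho(s))\,1_{(-\infty,-\theta)}(H_\beta)\approx0$.*

## 5 Extension of dynamical localization to slow driving

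We keep the notation of Section 4 and put $\ell:=\lceil(\log\varepsilon)^2\rceil$.

### 5.1 Nonresonant sites

Fix $s_0\in[-1,1]$ and $E\in[-4a,4a]$. Let $G_x$ be the resolvent at energy $E$ of $H(s_0)$ restricted to $B_\ell(x)$. We call the site $x$ *nonresonant* if
$$\|G_x\|\le\lambda^{-1/4}\qquad\text{and}\qquad|G_x(x,u)|\le\mathrm e^{-c_0\ell}\quad\text{for }\ell-r<|u-x|\le\ell.$$
This property depends only on the potential in $B_\ell(x)$. For small fixed $c_0>0$, Lemma 2.1 (1) and (2.2) give
$$\mathbb P(x\text{ is resonant})\le C\ell^2\lambda^{1/4}.\tag{5.1}$$

**Lemma 5.1.** *Let $\psi_0$ be a unit vector in the range of $1_{[E-\lambda,E+\lambda]}(h(s_0))$, and put $\psi(s):=U(s,s_0)\psi_0$. If all sites in $B_{n\ell}(x)$ are nonresonant, then*
$$|\psi(s,x)|\le C_n\lambda^{n/2}\qquad\text{for }s\in[s_0,s_0+\lambda].$$

**Proof.** Put $D:=\mathrm i\varepsilon\partial_s-E$. We first show that, on the given time interval,
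$$\|D^m\psi(s)\|\le C_m\lambda^m\qquad\text{for all }m.\tag{5.2}$$

Choose $\varphi\in C_{\mathrm c}^\infty(\mathbb R)$ equal to $1$ on $[-3,3]$, and set $F(s):=\varphi((h(s)-E)/\lambda)$. Proposition 4.2 and $v\le1$ give $\|(1-F)\psi\|=\mathcal O(\varepsilon^\infty)$. Hence
$$D\psi=M\psi+\xi,\qquad M:=(H(s)-E)F(s),\qquad\|\xi\|=\mathcal O(\varepsilon^\infty).$$
All derivatives $(\varepsilon\partial_s)^m\xi$ are bounded. The Landau–Kolmogorov interpolation inequalities, applied on an interval of length $\lambda\ge\varepsilon$, show that they are $\mathcal O(\varepsilon^\infty)$ too.

By Lemma 4.1, $\|M\|\le C\lambda$ and $\|(\varepsilon\partial_s)^mM\|\le C_m(\varepsilon/\eta)^m\le C_m\lambda^{m+1}$ for $m\ge1$. Now (5.2) follows by induction from
$$D^{m+1}\psi=\sum_{i=0}^m\binom mi\bigl((\mathrm i\varepsilon\partial_s)^iM\bigr)\,D^{m-i}\psi+D^m\xi.$$

Next we invert the equation locally. Let $\mathcal G$ be the matrix whose row $x$ is $G_x(x,\cdot)$ if $x$ is nonresonant, and zero otherwise. It is independent of $s$, has range $\ell$, and satisfies $\|\mathcal G\|\le C\ell\lambda^{-1/4}\le C\lambda^{-1/2}$. The geometric resolvent identity reads
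$$1_{\{\text{nonresonant sites}\}}=\mathcal G\,(H(s_0)-E)+\mathcal R,$$
where $\mathcal R$ collects the hopping terms across the boundaries of the boxes. By the definition of nonresonance, $\mathcal R\approx0$.

The Schrödinger equation says that $(H(s_0)-E)\psi=\tilde D\psi$, with
$$\tilde D:=D-\beta\bigl(g(s)-g(s_0)\bigr)\Lambda_2.$$
Thus $\psi=\mathcal G\tilde D\psi+\mathcal R\psi$ at nonresonant sites. Since $\tilde D$ does not couple different sites, the hypothesis allows us to iterate $n$ times:
$$\psi(s,x)=\bigl((\mathcal G\tilde D)^n\psi\bigr)(s,x)+\sum_{i<n}\bigl((\mathcal G\tilde D)^i\mathcal R\psi\bigr)(s,x).$$

Say that a vector-valued function $\phi$ has size $K$ if $\|D^m\phi\|\le C_mK\lambda^m$ for all $m$. By (5.2), $\psi$ has size $1$. The operator $\tilde D$ multiplies the size by $\lambda$, because $|(\varepsilon\partial_s)^m(g(s)-g(s_0))|\le C_m\lambda^{m+1}$. The operators $\mathcal G$ and $\mathcal R$ commute with $D$, and they multiply the size by $\lambda^{-1/2}$ and $\mathcal O(\varepsilon^\infty)$ respectively. This proves the claim. □

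### 5.2 Confinement in space

Choose $0\le\chi\in C_{\mathrm c}^\infty((-1,1))$ with $\sum_{k\in\mathbb Z}\chi(\cdot-k)=1$, and set
$$\chi_E:=\chi\bigl((\cdot-E)/\lambda\bigr),\qquad f:=\sum_{E\in\lambda\mathbb Z\cap[-4a,4a]}\chi_E.$$
Then $0\le f\le1$, and $f=1$ on $[-3a,3a]$.

**Lemma 5.2 (One time step).** *For $s_0,s\in[-1,1]$ with $0\le s-s_0\le\lambda$ and for all $y$,*
$$\mathbb E\,\bigl\|1_{\{|\cdot-y|>\lambda^{-3}\}}\;U(s,s_0)\,f(h(s_0))\,\delta_y\bigr\|=\mathcal O(\varepsilon^\infty).$$

**Proof.** Sites farther than $\varepsilon^{-2}$ from $y$ contribute $\mathcal O(\varepsilon^\infty)$ by Lemmas 2.4 (1) and 4.1 (3). The number of remaining sites, and the number of energies $E$, are polynomial in $1/\varepsilon$. It therefore suffices to bound a single entry of $U(s,s_0)F$, where $F:=\chi_E(h(s_0))$, at a pair with $|x-y|>\lambda^{-3}$.

Fix $n$ and consider the shells
$$\bigl\{z:\ \bigl||z-x|-10\,in\ell\bigr|\le2n\ell\bigr\},\qquad i=1,\dots,n.$$
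By (5.1), each contains a resonant site with probability at most $C_n\ell^4\lambda^{1/4}\le C_n\lambda^{1/5}$. These $n$ events are independent. So outside an event of probability $C_n\lambda^{n/5}$, one of the shells is entirely nonresonant.

Let $S=B_{10in\ell}(x)$ be the box belonging to such a shell. The commutator $[H(s'),1_S]=[T,1_S]$ is supported on $C_n\ell$ sites, and Lemma 5.1 applies to each of them. Hence
$$\|[T,1_S]\,U(s',s_0)F\|\le C_n\ell\lambda^{n/2},\qquad s'\in[s_0,s].$$
Integrating $\partial_{s'}(U^*1_SU)=\mathrm i\varepsilon^{-1}U^*[T,1_S]U$ gives
$$\|1_S\,U(s,s_0)F-U(s,s_0)\,1_SF\|\le C_n\varepsilon^{-1}\ell\lambda^{n/2}.$$
Finally, $\|1_SF\delta_y\|=\mathcal O(\varepsilon^\infty)$ by Lemma 4.1 (3), since $\eta|x-y|>\lambda^{-1}$. As $x\in S$, we conclude that
$$\mathbb E\,|(U(s,s_0)F)(x,y)|\le C_n\bigl(\varepsilon^{-1}\ell\lambda^{n/2}+\lambda^{n/5}\bigr).$$
Here $n$ is arbitrary. □

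From now on we write
$$\Pi:=1_{[-2a,2a]}(H),\qquad Y(s):=U(s,-1)\,\Pi.$$
Theorem 1.4 is the statement $Y(s)\in\mathcal A$.

**Proof (Theorem 1.4).** Divide $[-1,s]$ at deterministic times $-1=s_0<\dots<s_N=s$ into $N\le3/\lambda$ intervals of length at most $\lambda$. Put $Z_i:=U(s_{i+1},s_i)f(h(s_i))$.

Proposition 4.2 and (4.4) give $f(h(s_i))Y(s_i)\approx Y(s_i)$. Since the $Z_i$ are contractions,
$$Y(s)\approx Z_{N-1}\cdots Z_0\,\Pi.$$
Let $q_i$ be the indicator function of $B_{(i+1)\lambda^{-3}}(y)$. By (2.3), $\mathbb E\|(1-q_0)\Pi\delta_y\|=\mathcal O(\varepsilon^\infty)$. Summing Lemma 5.2 over polynomially many columns gives $\mathbb E\|(1-q_{i+1})Z_iq_i\|=\mathcal O(\varepsilon^\infty)$. A telescoping sum then yields $\mathbb E\|(1-q_N)Y(s)\delta_y\|=\mathcal O(\varepsilon^\infty)$. Thus
$$\mathbb E|Y(s)(x,y)|=\mathcal O(\varepsilon^\infty)\qquad\text{for }|x-y|\ge\varepsilon^{-5\kappa}.\tag{5.3}$$

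For $|x-y|\le\varepsilon^{-5\kappa}$ we use $\|Y\|\le1$. For $\varepsilon^{-5\kappa}\le|x-y|\le\varepsilon^{-2}$ we use (5.3). Beyond that distance we use Lemma 2.4 (1) and (2.3). Together these give
$$\mathbb E|Y(s)(x,y)|\le C_{\kappa,n}\,\varepsilon^{-5\kappa n}\langle x-y\rangle^{-n}.$$
The operator $Y(s)$ does not depend on $\kappa$, which can be taken arbitrarily small. □

### 5.3 The driven Fermi projection

**Proposition 5.3.** *For $s\in[0,1]$ we have $\varrho(s)-P\in\mathcal A_2$.*

**Proof.** We first compare $Y$ with
$$Y_0(s):=\mathrm e^{-\mathrm i(s+1)H/\varepsilon}\,\Pi\,\mathrm e^{-\mathrm i\phi(s)\Lambda_2}\in\mathcal A,\qquad\phi(s):=\frac\beta\varepsilon\int_{-1}^s\mathrm ds'\,g(s').$$
The vector $Y_0(s)\delta_y$ solves the Schrödinger equation in which $\Lambda_2$ is replaced by the number $\Lambda_2(y)$. By Duhamel's formula and Theorem 1.4,
$$\mathbb E\|(Y(s)-Y_0(s))\delta_y\|\le\frac1\varepsilon\int_{-1}^s\mathrm ds'\,\mathbb E\|[\Lambda_2,Y(s')]\delta_y\|\le C_n\varepsilon^{-2}\langle y_2\rangle^{-n}.$$
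Hence $Y-Y_0\in\mathcal A_2$. Since $\Lambda_2$ is central modulo $\mathcal A_2$, it follows that $YPY^*=P\Pi$ modulo $\mathcal A_2$.

Let $\Pi_-$, $\Pi_0$ and $\Pi_+$ be the spectral projections of $H_\beta$ for $(-\infty,-a)$, $[-a,a]$ and $(a,\infty)$. Corollary 4.3 gives $\varrho\approx\Pi_-+\varrho\,\Pi_0$. Proposition 4.2, applied backwards in time, gives $U(-1,s)\Pi_0\approx\Pi\,U(-1,s)\Pi_0$. Therefore
$$\varrho\approx\Pi_-+YPY^*\,\Pi_0.$$

We reduce the right-hand side modulo $\mathcal A_2$ by means of (2.4). For $b\in\{0,\beta\}$ we have, almost surely,
$$P_0^{-a-b}+P\,\Pi\,\bigl(P_0^{a-b}-P_0^{-a-b}\bigr)=P.$$
Thus $\varrho-P\in\mathcal A_2+\mathcal N$. This gives the required bounds for $|x-y|+|x_2|\le\varepsilon^{-2}$, and Lemma 2.4 (2) covers the rest. □

## 6 The Hall current

Throughout this section $s\in[0,1]$ and $\varrho=\varrho(s)$.

### 6.1 An exact formula

For a projection $Q\in\mathcal A$ define
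$$\Omega_Q(A):=Q\bigl[[Q,A],[Q,\Lambda_1]\bigr],\qquad K_Q:=[Q,[Q,\Lambda_1]]\in\mathcal A_1.$$
With this notation $\sigma_{\mathrm H}=\mathrm i\operatorname{Tr}\Omega_P(\Lambda_2)$. The operator $\Lambda_1-K_Q$ is the block-diagonal part of $\Lambda_1$ with respect to $Q$. Expanding in blocks gives
$$\Omega_Q(A)=[QAQ,\Lambda_1]-[QAQ,K_Q]-Q[A,\Lambda_1]Q.\tag{6.1}$$

**Lemma 6.1.** *The following holds almost surely:*

1. *If $A\in\mathcal A_2$, then $\operatorname{Tr}\Omega_Q(A)=-\operatorname{Tr}\bigl(Q[A,\Lambda_1]\bigr)$.*
2. $\mathrm i\operatorname{Tr}\Omega_\varrho(\Lambda_2)=\sigma_{\mathrm H}$.
3. *$\Omega_\varrho(H_\beta)\in\mathcal A_1\cap\mathcal A_2$, and*
$$j(s)=\beta\,\sigma_{\mathrm H}-\mathrm i\operatorname{Tr}\Omega_\varrho(H_\beta).\tag{6.2}$$

**Proof.**

1. All three terms in (6.1) lie in $\mathcal A_1\cap\mathcal A_2$. The first has zero diagonal, and the second has zero trace by Lemma 2.3 (3).

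2. Let $\Lambda^{(m)}$ be the indicator function of $\{x_2\ge m\}$. The difference $\Lambda_2-\Lambda^{(m)}$ belongs to $\mathcal A_2$ and commutes with $\Lambda_1$. By (1), $\operatorname{Tr}\Omega_Q(\Lambda^{(m)})$ does not depend on $m$.

   Expand $\Omega_\varrho(\Lambda^{(m)})-\Omega_P(\Lambda^{(m)})$ into terms that each contain a factor $\varrho-P$. Every term decays rapidly away from each of the three lines $x_1=0$, $x_2=0$ and $x_2=m$. Its trace therefore tends to zero in $L^1(\mathbb P)$ as $m\to\infty$ at fixed $\varepsilon$.

3. The first claim follows from $[\varrho,H_\beta]=[\varrho-P,H]+\beta[\varrho,\Lambda_2]\in\mathcal A_2$.

   Put $B:=\varrho H\varrho-PHP\in\mathcal A_2$. Subtract (6.1) for $(P,H)$ from (6.1) for $(\varrho,H)$, and use $\Omega_P(H)=0$:
$$\Omega_\varrho(H)=[B,\Lambda_1]-[B,K_\varrho]-[PHP,K_\varrho-K_P]-\bigl(\varrho[H,\Lambda_1]\varrho-P[H,\Lambda_1]P\bigr).$$
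   The first commutator has zero diagonal. The next two have zero trace by Lemma 2.3 (3), since $K_\varrho-K_P\in\mathcal A_1\cap\mathcal A_2$. The last bracket equals
$$(\varrho-P)[H,\Lambda_1]\varrho+P[H,\Lambda_1](\varrho-P).$$
   By cyclicity and $\varrho(\varrho-P)+(\varrho-P)P=\varrho-P$, its trace is $-\mathrm i\,j(s)$. Hence $j(s)=-\mathrm i\operatorname{Tr}\Omega_\varrho(H)$. Now insert $H=H_\beta-\beta\Lambda_2$ and use (2). □

### 6.2 The charge carried by localized states

For each eigenfunction $\psi_E$ of $H_\beta$ with $|E|\le a$, let $x_E$ be the lexicographically first point where $|\psi_E|$ is maximal. For $S\subseteq\mathbb Z^2$, let $\Pi_S$ project onto the eigenfunctions with $x_E\in S$. Since $|\psi_E(x)|^2\le|\psi_E(x)|\,|\psi_E(x_E)|$, estimate (2.3) implies
$$\mathbb E\|\Pi_S\delta_x\|^2\le C\sum_{z\in S}\mathrm e^{-c|x-z|}.\tag{6.3}$$

**Lemma 6.2.** *There is a selfadjoint $A\in\mathcal A_2$, independent of $s$, such that the following holds:*

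1. *$\mathrm e^{\mathrm itA}-1\in\mathcal A_2$, uniformly in $t\in\mathbb R$.*
2. $[H_\beta-A,\varrho(s)]\in\mathcal N$.

**Proof.** Fix an integer $k\ge1$. By Proposition 5.3, for small $\varepsilon$ we have $\mathbb E|(\varrho-P)(x,y)|\le\varepsilon^k$ whenever $|y_2|\ge\frac12\varepsilon^{-1/k}$. Let $k=k(\varepsilon)$ tend to infinity slowly enough. We obtain a deterministic length $R=R(\varepsilon)\ge(\log\varepsilon)^2$ with
$$R\le C_\kappa\varepsilon^{-\kappa}\ \text{ for all }\kappa>0,\qquad(\varrho-P)\,1_{\{|x_2|\ge R/2\}}\in\mathcal N.\tag{6.4}$$

Split $\Pi_0=\Pi_\downarrow+\Pi_{\mathrm{strip}}+\Pi_\uparrow$ according to whether the second coordinate of $x_E$ lies below $-R$, in $[-R,R]$, or above $R$. Set
$$A:=H_\beta\,\Pi_{\mathrm{strip}}.$$
Both $A$ and $\mathrm e^{\mathrm itA}-1$ are bounded functions of $H_\beta$ times $\Pi_{\mathrm{strip}}$. They lie in $\mathcal A_2$ by (2.3), (6.3) and the upper bound on $R$. This proves (1).

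By (6.3), $\Pi_\downarrow=1_{\{x_2\le-R/2\}}\Pi_\downarrow$ and $\Pi_\uparrow=1_{\{x_2\ge R/2\}}\Pi_\uparrow$ modulo $\mathcal N$. Combining this with (6.4), Lemma 2.1 (3) and Corollary 4.3, we find, modulo $\mathcal N$,
$$\varrho\,\Pi_\downarrow=P_\beta^0\,\Pi_\downarrow,\qquad\varrho\,\Pi_\uparrow=P_\beta^\beta\,\Pi_\uparrow,\qquad\varrho\,\Pi_-=\Pi_-,\qquad\varrho\,\Pi_+=0.$$
So with $\Pi':=1-\Pi_{\mathrm{strip}}$, the operator $\varrho\,\Pi'$ agrees modulo $\mathcal N$ with a spectral projection of $H_\beta$. Therefore
$$[H_\beta-A,\varrho]=H_\beta\,(\varrho\,\Pi')^*-(\varrho\,\Pi')\,H_\beta\in\mathcal N.\qquad\square$$

**Proof (Theorem 1.3 (1)).** Lemma 6.2 (2) gives $\Omega_\varrho(H_\beta-A)\in\mathcal A_1\cap\mathcal A_2\cap\mathcal N$. By Lemma 2.3 (2) and Lemma 6.1,
$$j(s)-\beta\,\sigma_{\mathrm H}=\operatorname{Tr}\bigl(\varrho(s)\,\mathrm i[A,\Lambda_1]\bigr)+\mathcal O(\varepsilon^\infty),$$
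where errors are measured in $L^1(\mathbb P)$.

Let $W(s):=\mathrm e^{\mathrm isA/\varepsilon}\in\mathcal A$. Then
$$\varepsilon\,\partial_s\bigl(W\varrho W^*\bigr)=-\mathrm i\,W\,[H_\beta-A,\varrho]\,W^*\in\mathcal N.$$
Hence $\varrho(s)=W(s)^*\varrho(0)W(s)$ modulo $\mathcal N$. Inserting this and using cyclicity turns the current into a total derivative:
$$\begin{aligned}
\int_0^1\mathrm ds\,\bigl(j(s)-\beta\,\sigma_{\mathrm H}\bigr)&=\int_0^1\mathrm ds\,\operatorname{Tr}\bigl(\varrho(0)\,W(s)\,\mathrm i[A,\Lambda_1]\,W(s)^*\bigr)+\mathcal O(\varepsilon^\infty)\\
&=\varepsilon\operatorname{Tr}\bigl(\varrho(0)\,[W(1)-1,\Lambda_1]\,W(1)^*\bigr)+\mathcal O(\varepsilon^\infty).
\end{aligned}$$
The operator under the last trace lies in $\mathcal A_1\cap\mathcal A_2$, by Lemma 6.2 (1). So by Lemma 2.3 (2) the right-hand side has $L^1(\mathbb P)$ norm at most $C_\kappa\varepsilon^{1-\kappa}$. Divide by $|\beta|$. □

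### 6.3 Small voltages

**Proof (Theorem 1.3 (2) and (3)).** With $U=U(s,-1)$ we have $\partial_s(U^*H(s)U)=\beta g'(s)\,U^*\Lambda_2U$. Thus $\|U^*H_\beta U-H\|\le C|\beta|$, and since $[P,H]=0$,
$$\|[\varrho,H_\beta]\|\le C|\beta|.$$

Apply Corollary 4.3 with $\lambda=\varepsilon^{1/6}$, so that $\theta\le C(|\beta|+\varepsilon^{1/6})$. With $\Pi_\theta:=1_{[-\theta,\theta]}(H_\beta)$ it gives
$$[\varrho,\Pi_\theta]\approx0,\qquad[\varrho,H_\beta]\approx\Pi_\theta\,[\varrho,H_\beta]\,\Pi_\theta.$$
Each of the two terms of $\Omega_\varrho(H_\beta)$ therefore carries a factor $\Pi_\theta$ on its far left or far right, up to $\mathcal O(\varepsilon^\infty)$. Hence
$$|\Omega_\varrho(H_\beta)(x,x)|\le C|\beta|\,\|\Pi_\theta\delta_x\|+\mathcal O(\varepsilon^\infty).$$
By (6.2), Wegner's estimate (2.2) and Lemma 2.3 (2), for every $\kappa>0$,
$$\mathbb E|j(s)-\beta\,\sigma_{\mathrm H}|\le C_\kappa\,\varepsilon^{-\kappa}|\beta|\,\theta^{1/2}+\mathcal O(\varepsilon^\infty).$$

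This proves (2) when $|\beta|\ge\varepsilon^M$, for any fixed $M$. For $|\beta|<\varepsilon^M$, Lemma 2.4 (3) shows that $j(s)/\beta$ differs from its value at $\beta=\varepsilon^M$ by $\mathcal O(\varepsilon^{M-C})$ in $L^1(\mathbb P)$. Taking $M$ large completes the proof of (2).

For (3), use (1) when $|\beta|\ge\varepsilon^{1/6}$, and integrate (2) over $s$ otherwise. The resulting bounds are $C_\kappa\varepsilon^{5/6-\kappa}$ and $C_\kappa\varepsilon^{1/12-\kappa}$. □

## Appendix A Stability of the mobility gap

The argument is the finite-volume criterion of [ASFH01]. We include it because $H_b$ is not translation invariant.

**Proof (Lemma 2.1).** Let $G=(H_b-z)^{-1}$ with $\operatorname{Re}z\in\Delta$ and $\operatorname{Im}z\ne0$, and put $\tau:=\alpha_0/2$.

**(1)** For $u\in B=B_\ell(x)$ we have
$$G_B(x,u)=G(x,u)+\sum_{p'\notin B,\;p\in B}G(x,p')\,T(p',p)\,G_B(p,u).\tag{A.1}$$
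When $b=0$, Assumption 1.2, (2.1) and the Cauchy–Schwarz inequality give $\mathbb E|G_B(x,u)|^\tau\le C\mathrm e^{-c|x-u|}$. The resolvent identity in $b$ and (2.1) then give
$$m_\ell:=\sup_x\ \max_{\ell-r<|u-x|\le\ell}\mathbb E|G_B(x,u)|^\tau\le C\mathrm e^{-c\ell}+C\ell^2|b|^\tau.\tag{A.2}$$

Let $O$ be the complement of $B_{\ell+r}(x)$, and let $y\in O$. Two geometric resolvent identities give
$$G(x,y)=\sum G_B(x,u)\,T(u,u')\,G(u',q)\,T(q,q')\,G_O(q',y).$$
The sum has $\mathcal O(\ell^2)$ terms, with $u\in B$, $q'\in O$ and $u',q\notin B\cup O$. The outer Green functions are independent of each other and of $V(u')$ and $V(q)$. By (2.1),
$$\mathbb E|G(x,y)|^\tau\le C\ell^2\,m_\ell\,\max_{q'}\mathbb E|G_O(q',y)|^\tau.$$

To return from $G_O$ to $G$, use
$$G_O(q',y)=G(q',y)+\sum_{p'\in O,\;p\notin O}G_O(q',p')\,T(p',p)\,G(p,y).$$
In each summand, resample the potential independently on $S=\{q',p',p\}$. Call the new potential $\hat V$ and the new resolvent $\hat G$. Then
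$$G(p,y)=\hat G(p,y)+\sum_{k\in S}G(p,k)\bigl(\hat V(k)-V(k)\bigr)\hat G(k,y).$$
The resolvent $\hat G$ has the same law as $G$ and does not depend on $V|_S$. Average over $V|_S$ first, using Cauchy–Schwarz and (2.1) with exponent $2\tau<1$. We obtain
$$\mathbb E|G(x,y)|^\tau\le C\ell^3\,m_\ell\max_{|k-x|\le\ell+2r}\mathbb E|G(k,y)|^\tau.$$

By (A.2), we can fix first $\ell$ and then $b_0$ so that the prefactor is at most $\frac12$. Iteration and (2.1) give
$$\mathbb E|G(x,y)|^\tau\le C\mathrm e^{-c|x-y|},\qquad|b|\le b_0.\tag{A.3}$$
Inserting (A.3) into (A.1) proves (1) with $\alpha=\tau/2$ for nonreal $z$. Fatou's lemma extends it to real $z$.

**(2)** We use the standard bound on the eigenfunction correlator ([ASFH01, Appendix A], [AW15, Chapter 7]):
$$\mathbb E\sup_{|f|\le1}\bigl|(f1_\Delta)(H_b)(x,y)\bigr|\le C\liminf_{\ell\to\infty}\int_\Delta\mathrm dz\;\mathbb E|G_{B_\ell(x)}(x,y)|^\alpha.$$
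Its constant does not depend on the deterministic background. By (1), the right-hand side decays exponentially, which implies pure point spectrum in $\Delta$. The point spectrum is almost surely simple [JL06]. The supremum therefore equals the sum in (2.3).

**(3)** As in [AG98], write $P_b^E$ as the integral of the resolvent over a rectangle that crosses the real axis at $E$ and below the spectrum. On the side through $E$ use (A.3) together with
$$|G(x,y)|\le|\operatorname{Im}z|^{\tau-1}\,|G(x,y)|^\tau.$$
On the other sides use the Combes–Thomas estimate. This proves the first bound.

For the second, let $G'$ be the resolvent of $H+b\Lambda_2(y)$, where $\Lambda_2(y)$ is a number. This operator differs from $H_b$ only at sites whose distance from $y$ is at least $|y_2|$. The resolvent identity and Cauchy–Schwarz give
$$\mathbb E|(G-G')(x,y)|^{\tau/2}\le C\mathrm e^{-c|y_2|}$$
on the contour. Integrate as before. □
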